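\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage[margin=2.5cm]{geometry}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\E}{\mathbb E}
\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}
\newcommand{\cE}{\mathcal E}
\newcommand{\cT}{\mathcal T}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\norm}[1]{\lVert #1\rVert}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}

\title[Multiple ergodic averages with two linear terms]{Pointwise convergence of multiple polynomial ergodic averages with two linear terms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the averages of $f_1(T^{P_1(n)}\omega)\cdots f_k(T^{P_k(n)}\omega)$ converge almost everywhere, both along the integers and along the primes, whenever $P_1,P_2$ are linear and the other polynomials have distinct degrees at least $3$. The number of polynomials, the bounded functions $f_j$ and the measure-preserving system are arbitrary. This answers a question of Bergelson for these families.
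\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $T$ be an invertible measure-preserving transformation of a probability space $(X,\mu)$. For $f_1,\ldots,f_k\in L^\infty(X)$, polynomials $P_1,\ldots,P_k\in\Z[n]$ and a weight $\nu$, we write
\[
A_N(\omega)=\frac1N\sum_{n=1}^N\nu(n)\,f_1(T^{P_1(n)}\omega)\cdots f_k(T^{P_k(n)}\omega).
\]
When $\nu=1$ these averages converge in $L^2$ \cite{HK,Lei}. Bergelson \cite[Question 9]{Ber} asked whether they converge almost everywhere. His question, which also allows several commuting transformations, is part of the \textit{Furstenberg--Bergelson--Leibman conjecture}.

For general systems, Bourgain gave a positive answer for one polynomial \cite{Bou89} and for two linear polynomials \cite{Bou90}. Krause, Mirek and Tao \cite{KMT} treated the pair $n,P(n)$, and Kosz, Mirek, Peluse, Wan and Wright \cite{KMPWW} treated any number of polynomials of distinct degrees. For one transformation, the last three results were extended to the von Mangoldt weight $\nu=\Lambda$ in \cite{FK}, \cite{KMTT} and \cite{Wan} respectively. Longer linear averages are handled in \cite{OAI} when $T$ is mixing. Our main result allows two linear terms and any number of terms of higher degree in the same average.

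\begin{thm}\label{main}
Let $k\ge3$, let $P_1,P_2$ have degree at most $1$, and let $3\le\deg P_3<\cdots<\deg P_k$. Let $\nu=1$ or $\nu=\Lambda$. Then for every system $(X,\mu,T)$ and all $f_1,\ldots,f_k\in L^\infty(X)$, the averages $A_N$ converge almost everywhere. The limit does not change if $f_3,\ldots,f_k$ are replaced by their conditional expectations on the rational Kronecker factor.
\end{thm}

For example, the theorem covers $n,2n,n^3,n^4,\ldots,n^k$ for every $k$. By partial summation, the case $\nu=\Lambda$ gives convergence of the averages over the primes.

The two kinds of terms behave differently. Averages along polynomials of distinct degrees only see frequencies close to rationals with small denominator, and the circle method of \cite{KMT,KMPWW} rests on this. A pair of linear terms is invariant under modulation, so it sees every frequency. A real-variable operator with both features is studied in \cite{BBL}.

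We do not settle Bergelson's question in full. We treat one transformation, and we allow neither a third linear term nor a quadratic term. The latter resonates with the linear ones through the identity $2n^2=x^2-2(x+n)^2+(x+2n)^2$, so the next theorem would be false for it.

Let $\Theta_R\subset\T=\R/\Z$ be the set of fractions with denominator at most $R$. We call $f\colon\Z\to\C$ \textit{$(R,M)$-minor} if $|\sum_{y\in B}f(y)e^{2\pi i\theta y}|\le M/R$ for every interval $B$ of length $M$ and every $\theta$ within $R/M$ of $\Theta_R$.

\begin{thm}[Minor arc estimate]\label{minor}
Let $P_1=an$ and $P_2=bn$ with $a,b$ distinct and nonzero, and let $P_3,\ldots,P_k$ have degrees $3\le d_3<\cdots<d_k$. There is $c_1\in(0,1)$ with the following property. Let $2\le R\le N$, let $J\subset[N]$ be an arithmetic progression and let $I$ be an interval of length $N^{d_k}$. If $f_1,\ldots,f_k\colon\Z\to\C$ are $1$-bounded and $f_j$ is $(R,N^{d_j})$-minor for some $j\ge3$, then
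\[
\E_{x\in I}\Big|\E_{n\in[N]}1_J(n)\prod_{i=1}^kf_i(x+P_i(n))\Big|\ll R^{-c_1}.
\]
\end{thm}

The closest earlier results are the finite field estimates of Kuca \cite{Kuc} and the inverse theorems of Bychawski, G{\l}owacki and Spyrydonov \cite[Theorems 1.2 and 1.3]{BGS} for $n,2n,n^3$.

\subsection{Notation}
Constant terms can be absorbed into the functions, terms with equal polynomials can be merged, and terms with $f_j=1$ can be added. So we assume throughout that $P_j(0)=0$ and that the $P_j$ are as in Theorem \ref{minor}. We put $d_1=d_2=1$.

We write $[N]=\{1,\ldots,N\}$, $e(t)=e^{2\pi it}$, $\widehat u(\xi)=\sum_yu(y)e(-\xi y)$, and $\norm\xi$ for the distance from $\xi$ to $\Z$. A function is $1$-bounded if its modulus is at most $1$. The symbol $\E$ denotes an average, and $\norm u_{L^p(I)}=(\E_{y\in I}|u(y)|^p)^{1/p}$. For periodic functions, $\E$ without a range and $\norm\cdot_p$ refer to the mean over a period. We write $\cT_R$ for the space of trigonometric polynomials with frequencies in $\Theta_R$. The set $\Theta_R$ is $R^{-2}$-separated and has at most $R^2$ elements.

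We put $\Delta_hu(y)=u(y)\overline{u(y+h)}$, iterate this for $h\in\Z^s$, and define
\[
\norm u_{U^s}^{2^s}=\sum_{y\in\Z,\,h\in\Z^s}\Delta_hu(y),\qquad \norm u_{U^s[N]}=\norm{u1_{[N]}}_{U^s}/\norm{1_{[N]}}_{U^s}.
\]

Implied constants may depend on the polynomials and on parameters that have been fixed. Always $0<\delta\le1/2$, and $R,S$ are large. A family of functions depending on $R$ is \textit{tame} if its $L^p$ norms, on specified intervals or over a period, are $\ll_{p,\eps}R^\eps$ for all $p<\infty$ and $\eps>0$. To \textit{truncate} a tame function is to set it to zero where its modulus exceeds $R^\eps$. This changes it by $O(R^{-A})$ in $L^p$, for all $A$ and $p$.

\subsection{Outline of the argument}

\subsubsection{The minor arc estimate}
Sections \ref{sec:lower} and \ref{sec:inverse} use the degree lowering method of Peluse and Prendiville \cite{Pel19,PP}. As in \cite{BGS}, we first analyse the dual of the last function, then replace the other functions by local phases, and then return to the last function.

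\subsubsection{Reduction to maximal estimates}
As in \cite{KMT}, we replace $f_3,\ldots,f_k$ by their projections to major arcs with denominators up to $R$, where $R$ is a power of $\log N$. For fixed $R$, convergence follows from \cite{Bou90}. It remains to show that doubling $R$ changes the averages by $O(R^{-c})$ at all scales $N$ simultaneously, outside a small set. Widening the arcs is handled by orthogonality. Adding new denominators is harder, because the change is small at each scale but has no evident decay in $N$.

\subsubsection{Few scales matter for the linear pair}
The main new ingredient is Theorem \ref{cover}. It compares the averages of $f_1(x+an)f_2(x+bn)$ at different scales, tested against all major arc weights at once. Every scale is close to one of $R^\eps$ representative scales, and the representatives are locally constant in $x$. The proof is a stopping time argument in the spirit of \cite{Bou90,Kra}; the closest result for arithmetic weights is \cite{FK}. Its core is Lemma \ref{events}: interactions among $L$ frequencies, taken modulo $\Theta_R$, can be charged so that a typical frequency is charged at only $O(\log L)$ scales.

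\subsubsection{Few scales matter for the other terms}
For $f_3,\ldots,f_k$ we use Bourgain's metric entropy method \cite{Bou89}, combined as in \cite{KMT} with an $L^p$-improving estimate. A union bound over the representatives then finishes the proof. It needs a single-scale estimate on every short interval, which we prove in Section \ref{sec:local}.

\section{Results regarding exponential sums and Gowers norms}

\begin{lem}[Weyl's inequality, see \cite{GT12}]\label{weyl}
Let $Q(n)=\sum_i\alpha_in^i$ be a real polynomial of bounded degree in $m=O(1)$ variables, and let $J\subset[-N,N]^m$ be a product of arithmetic progressions. If $|\sum_{n\in J}e(Q(n))|\ge\delta N^m$, then there is a positive integer $q\le\delta^{-O(1)}$ with $\norm{q\alpha_i}\le\delta^{-O(1)}N^{-|i|}$ for all $i\ne0$.
\end{lem}

For $j\ge3$, the set of $\theta$ with $|\E_{n\in[N]}e(\theta P_j(n))|\ge\delta$ therefore has measure at most $\delta^{-O(1)}N^{-d_j}$. Letting $N\to\infty$, we also see that $G_j(\theta)=\E_ne(\theta P_j(n))$ has modulus at least $\delta$ for at most $\delta^{-O(1)}$ rational $\theta\in\T$. So we can fix $s_0>2$ with
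\begin{equation}\label{moments}
\int_\T|\E_{n\in[N]}e(\theta P_j(n))|^{s_0}d\theta\ll N^{-d_j},\qquad\sum_{\theta\in\mathbb Q/\Z}|G_j(\theta)|^{s_0}\ll1.
\end{equation}
We define $r>2$ by $1/r=1/2-1/s_0$.

If $\Xi\subset\T$ has spacing $\gg1/M$ and $u$ is supported on an interval of length $O(M)$, the large sieve \cite[Chapter 7]{IK} gives $\sum_{\xi\in\Xi}|\widehat u(\xi)|^2\ll M\sum|u|^2$. By duality and interpolation,
\begin{equation}\label{HY}
\Big\|\sum_{\xi\in\Xi}c_\xi e(\xi\,\cdot)\Big\|_{L^t(I)}\ll\norm c_{\ell^{t'}}\qquad(t\ge2,\ 1/t+1/t'=1,\ |I|\ge M).
\end{equation}
Suppose that $H$ is a trigonometric polynomial whose denominators and whose sum of absolute coefficients are $R^{O(1)}$. For even $p$, summing geometric series gives
\begin{equation}\label{means}
\E_{y\in I}|H(y)|^p=\norm H_p^p+O(R^{O(p)}/|I|).
\end{equation}

Let $J\subset[N]$ be a progression of step $q$ and let $0<\eta<1$. Averaging the translates of $1_J$ by $qi$, $0\le i<\eta N$, gives $\chi\colon\Z\to[0,1]$ with
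\begin{equation}\label{smooth}
\sum_n|1_J(n)-\chi(n)|\le2\eta N,\qquad\int_\T|\widehat\chi|\le\eta^{-1/2}.
\end{equation}
This lets us replace $1_J$ by linear phases. A phase $e(\beta n)$ is the product of a character of $x$ and a character of $x+an$, so it can be absorbed into functions of those variables.

\begin{lem}\label{pair}
Let $u_0,u_1,u_2\colon\Z\to\C$ be finitely supported, with $u_0$ $1$-bounded and $\sum|u_i|^2\ll N$ for each $i$. If $\norm{\widehat{u_1}}_\infty\ll\delta N$ or $\norm{\widehat{u_2}}_\infty\ll\delta N$, then for every progression $J\subset[N]$ and every $\beta$,
\[
\sum_x\sum_{n\in J}u_0(x)u_1(x+an)u_2(x+bn)e(\beta n)\ll\delta^{1/2}N^2.
\]
\end{lem}

\begin{proof}
Use \eqref{smooth} with $\eta=\delta$. The error is $O(\delta N^2)$, so it suffices to bound the sum over all $(x,n)\in\Z^2$, without a phase, by $O(\delta N^2)$. That sum is the mean of $\prod_i\widehat{u_i}(\zeta_i)$ over the group $\{\zeta\in\T^3:\zeta_0+\zeta_1+\zeta_2=a\zeta_1+b\zeta_2=0\}$. Each coordinate is uniformly distributed on this group, so Cauchy--Schwarz and Parseval give the bound.
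\end{proof}

Part (i) of the next theorem is a case of \cite[Theorem 1.6]{KKL}, after merging equal polynomials and bounding the box norm there by a Gowers norm; see also \cite[Theorem 6.1]{Pel20}. Part (ii) is the generalised von Neumann theorem of \cite{MTW}.

\begin{thm}[Gowers norm control]\label{control}
Let $Q_0=0,Q_1,\ldots,Q_m\in\Z[n]$ have zero constant term, with $d=\deg Q_m>\deg Q_i$ for $i<m$. There is $s=O(1)$ with the following property. Let $g,u_0,\ldots,u_m$ be $1$-bounded, with the $u_i$ supported on a common interval of length $O(N^d)$. Suppose that $N\ge\delta^{-C}$ for a large constant $C$, and that
\[
\Big|\sum_x\E_{n\in[N]}g(n)\prod_{i=0}^mu_i(x+Q_i(n))\Big|\ge\delta N^d.
\]
Then \textup{(i)} if $g=1$, we have $\norm{u_m}_{U^s}^{2^s}\ge\delta^{O(1)}N^{d(s+1)}$; and \textup{(ii)} $\norm g_{U^s[N]}\ge\delta^{O(1)}$.
\end{thm}

For $\phi\colon\Z^s\to\T$ and $h^0,h^1\in\Z^s$, put $\phi(h^0;h^1)=\sum_{v\in\{0,1\}^s}(-1)^{|v|}\phi(h_1^{v_1},\ldots,h_s^{v_s})$. We say that $\phi$ has \textit{low rank} if it is a sum of $s$ functions, the $i$th of which does not depend on $h_i$.

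\begin{lem}[{\cite[Lemmas 6.3 and 6.4]{PP}}]\label{PP}
Let $F=\E_{n\in[N]}F_n$, where the $F_n$ are $1$-bounded and supported on one interval of length $M$. Let $\mathcal H\subset[-M,M]^s$, and suppose that $\sum_{h\in\mathcal H}|\sum_y\Delta_hF(y)e(\phi(h)y)|\ge\delta M^{s+1}$. Then
\begin{enumerate}
\item[(i)] $\sum_{h^0,h^1\in\mathcal H}|\sum_y\E_{n\in[N]}\Delta_{h^0-h^1}F_n(y)e(\phi(h^0;h^1)y)|\ge\delta^{O_s(1)}M^{2s+1}$;
\item[(ii)] if $\phi$ has low rank, then $\norm F_{U^{s+1}}^{2^{s+1}}\ge\delta^{O_s(1)}M^{s+2}$.
\end{enumerate}
\end{lem}

The primes enter through the following lemma, which uses Heath-Brown's approximant to $\Lambda$, as do \cite{KMTT,FK}.

\begin{lem}\label{weight}
Let $\nu\in\{1,\Lambda\}$. There are tame $\nu_R\in\cT_R$ with Fourier coefficients of modulus at most $1$ such that, for every $s\ge2$ and some $c=c(s)>0$,
\[
\norm{\nu-\nu_R}_{U^s[N]}\ll_{s,A}R^{-c}\qquad\text{whenever }R\le(\log N)^A.
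\]
\end{lem}

\begin{proof}
For $\nu=1$ take $\nu_R=1$. For $\nu=\Lambda$, put $g_p(n)=\frac p{p-1}1_{p\nmid n}-1$ for primes $p$, put $g_q=\prod_{p\mid q}g_p$ for squarefree $q$, and let $\nu_R=\sum_{q\le R}g_q$. The Fourier coefficients of $g_q$ are $\pm1/\varphi(q)$ at the reduced fractions with denominator $q$. Also $|\nu_R(n)|\ll\#\{d\le R:d\mid n\}\log R$, so $\nu_R$ is tame.

Let $\Lambda'=\prod_{p\le z}(1+g_p)$ with $z=\exp((\log N)^{1/10})$. By a theorem of Leng \cite{Len}, which uses \cite{LSS}, we have $\norm{\Lambda-\Lambda'}_{U^s[N]}\ll_B(\log N)^{-B}$ for every $B$.

We first estimate the normalised $U^s$ norm of $\Lambda'-\nu_R$ over a period. This function is a sum of $g_q$ with $q>R$. Expand the $2^s$th power of the norm and factor each term over the primes. The factor at $p$ is the mean of a product of copies of $g_p$ over a set of vertices of the cube. It vanishes for a single vertex. For two or more vertices it is $O(p^{-2})$, because vertices are pairwise independent, $|g_p|\le1$ and $\E|g_p|\le2/p$. The total is at most $\sum_{q>R}\prod_{p\mid q}O(p^{-2})\ll R^{-1/2}$, the sum being over squarefree $q$.

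To pass to $[N]$, use the fundamental lemma of sieve theory \cite[Chapter 6]{IK} with level $\exp(\sqrt{\log N})$. It gives a divisor sum $\Lambda''\ge\Lambda'$ such that $\Lambda''-\Lambda'$ has mean $O(\exp(-(\log N)^{1/3}))$, both on $[N]$ and over a period. Its higher moments are $(\log N)^{O(1)}$, so its $L^{2^s}$ norm, and hence its $U^s$ norm, is $O_B((\log N)^{-B})$ in both senses. Finally $\Lambda''-\nu_R$ is a trigonometric polynomial with denominators and coefficient sum $N^{o(1)}$, so its two $U^s$ norms differ by $O(N^{-c})$.
\end{proof}

\section{Degree lowering}\label{sec:lower}

In this section and the next, functions are $1$-bounded and $N\ge\delta^{-C}$ for a large constant $C$. Let $2\le l\le k$. Given an interval $I$ of length $N^{d_l}$, a progression $J\subset[N]$ and a real polynomial $Q(n)=\sum_{i\le d_k}\alpha_in^i$, called the phase, put
\[
\Gamma_l(f_0,\ldots,f_l)=\E_{x\in I}\E_{n\in[N]}1_J(n)e(Q(n))f_0(x)\prod_{j=1}^lf_j(x+P_j(n)).
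\]
If $l\ge3$ and $f_l=e(\theta\,\cdot)$, then by subdividing $I$ we can write $\Gamma_l$ as an average of forms $\Gamma_{l-1}$ with phase $Q+\theta P_l$.

\begin{prop}[Degree lowering]\label{lower}
Suppose that $|\Gamma_l(f_0,\ldots,f_l)|\ge\delta$.
\begin{enumerate}
\item[(i)] There is a positive integer $q\le\delta^{-O(1)}$ with $\norm{q\alpha_i}\le\delta^{-O(1)}N^{-i}$ for all $i>\max(d_l,2)$.
\item[(ii)] If $l\ge3$, there is $\theta$ with $|\Gamma_l(f_0,\ldots,f_{l-1},e(\theta\,\cdot))|\ge\delta^{O(1)}$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $l=2$. The forms $x,x+an,x+bn,n$ are pairwise independent, so the generalised von Neumann inequality for linear forms \cite{GT10} gives $\norm{1_Je(Q)}_{U^3}^8\ge\delta^{O(1)}N^4$. Expand this as a sum over $(n,h)\in[-N,N]^4$ and replace the eight cutoffs by linear phases using \eqref{smooth}. For $i\ge3$, the coefficient of $n^{i-3}h_1h_2h_3$ in the resulting phase is $-i(i-1)(i-2)\alpha_i$. Lemma \ref{weyl} gives (i).

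Now let $l\ge3$ and assume (i) for $l-1$. Let $F=\E_{n\in[N]}F_n$, where
\[
F_n(y)=1_J(n)e(Q(n))\,(f_01_I)(y-P_l(n))\prod_{1\le j<l}f_j(y-P_l(n)+P_j(n)).
\]
These functions are supported on an interval of length $M\asymp N^{d_l}$, and $\Gamma_l=N^{-d_l}\sum Ff_l$. By Cauchy--Schwarz, $\Gamma_l(f_0,\ldots,f_{l-1},\overline F)\gg\delta^2$. Replace $1_J$ by a linear phase. Every polynomial in $n$ of degree at most $d_k$ is a sum of polynomials in the forms $x+in$, $0\le i\le d_k$, so the whole phase can be absorbed into additional linear terms. Theorem \ref{control}(i) gives
\begin{equation}\label{Us}
\norm F_{U^s}^{2^s}\ge\delta^{O(1)}M^{s+1}
\end{equation}
for some $2\le s\ll1$.

Suppose that $s\ge3$. By the $U^2$ inverse theorem there are a set $\mathcal H\subset[-M,M]^{s-2}$ of density $\delta^{O(1)}$ and a function $\phi$ such that
\begin{equation}\label{corr}
\Big|\sum_y\Delta_hF(y)e(\phi(h)y)\Big|\ge\delta^{O(1)}M\qquad(h\in\mathcal H).
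\end{equation}
By Lemma \ref{PP}(i) there is $h^1$ such that, for a proportion $\delta^{O(1)}$ of $h\in\mathcal H$,
\[
\Big|\sum_y\E_{n\in[N]}\Delta_{h-h^1}F_n(y)e(\theta_hy)\Big|\ge\delta^{O(1)}M,\qquad\text{where }\theta_h=\phi(h;h^1).
\]
Differencing cancels $e(Q(n))$. After the substitution $y=x+P_l(n)$, the left side is $N^{d_l}$ times the modulus of an average of forms $\Gamma_{l-1}$ with phase $\theta_hP_l$. Since $d_l>\max(d_{l-1},2)$, the induction hypothesis puts $\theta_h$ within $\delta^{-O(1)}/M$ of $\Theta_{\delta^{-O(1)}}$.

So for any fixed $C'$, there is a subset of density $\delta^{O(1)}$ on which $\theta_h$ is constant up to an error $\delta^{C'}/M$. Every term of $\phi(h;h^1)$ other than $\phi(h)$ omits a coordinate of $h$. Hence on this subset $\phi$ is within $\delta^{C'}/M$ of a low rank function. For $C'$ large, \eqref{corr} survives this change of $\phi$, and Lemma \ref{PP}(ii) gives \eqref{Us} with $s-1$ in place of $s$.

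We thus reach $s=2$, and find $\theta$ with $|\sum_yF(y)e(\theta y)|\ge\delta^{O(1)}M$. This is (ii). It provides a large form $\Gamma_{l-1}$ with phase $Q+\theta P_l$, whose coefficients in degrees above $d_l$ are those of $Q$. So (i) follows from the induction hypothesis.
\end{proof}

\section{Inverse theorem for $f_1,\ldots,f_k$}\label{sec:inverse}

A \textit{$j$-block} is an interval of the form $mN^{d_j}+[N^{d_j}]$ with $m\in\Z$.

\begin{thm}[Inverse theorem]\label{inverse}
Suppose that $Q=0$ and $|\Gamma_l(f_0,\ldots,f_l)|\ge\delta$. Then for $1\le j\le l$,
\[
\sum_B\sup_\theta\Big|\sum_{y\in B}f_j(y)e(\theta y)\Big|\ge\delta^{O(1)}N^{d_l},
\]
where $B$ runs over the $j$-blocks within $O(N^{d_l})$ of $I$. If $j\ge3$, the supremum may be restricted to $\theta$ within $\delta^{-O(1)}N^{-d_j}$ of $\Theta_{\delta^{-O(1)}}$.
\end{thm}

\begin{proof}
The case $l=2$ follows from Lemma \ref{pair}. Let $l\ge3$ and assume the theorem for $l-1$.

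First let $j<l$. By Proposition \ref{lower}(ii) we may replace $f_l$ by $e(\theta\,\cdot)$. Part (i) for $l-1$ puts $\theta$ within $\delta^{-O(1)}N^{-d_l}$ of $\Theta_{\delta^{-O(1)}}$. We can then split $J$ into $\delta^{-O(1)}$ progressions on which $e(\theta P_l(n))$ is constant up to any prescribed power of $\delta$. For one of them, a proportion $\delta^{O(1)}$ of the pieces of $I$ of length $N^{d_{l-1}}$ carry a form $\Gamma_{l-1}$ with zero phase and modulus at least $\delta^{O(1)}$. We apply the induction hypothesis to these pieces and sum. Each block is counted $O(1)$ times.

For $j=l$ we begin by simplifying the other functions. For $1\le i<l$, write $\Gamma_l=N^{-d_l}\sum D_if_i$, where the dual function $D_i$ is $1$-bounded and supported within $O(N^{d_l})$ of $I$. The form is $\gg\delta^2$ with $\overline{D_i}$ in place of $f_i$, so the case just proved applies to $\overline{D_i}$. It shows that the form remains at least $\delta^{O(1)}$ for some choice of $f_i$ which equals a phase $e(\theta_By+\beta_B)$ on each $i$-block $B$. We make this replacement for $i=1,\ldots,l-1$ in turn.

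Cut $J$ into $O(1/\eta)$ pieces of diameter at most $\eta N$, where $\eta$ is a large power of $\delta$. For each piece and all but a proportion $O(\eta)$ of $x\in I$, every $x+P_i(n)$ with $i<l$ stays in one $i$-block as $n$ runs over the piece. So there are a piece $J'$, a number $\delta_1=\delta^{O(1)}$ and a set $E\subset I$ of density at least $\delta_1$ with the following properties. For $x\in E$, the product $\prod_{1\le i<l}f_i(x+P_i(n))$ equals $e(Q_x(n))$ on $J'$ for a polynomial $Q_x$ of degree less than $d_l$, and
\begin{equation}\label{Qx}
|\E_{n\in[N]}1_{J'}(n)e(Q_x(n))f_l(x+P_l(n))|\ge\delta_1.
\end{equation}

Apply Proposition \ref{lower}(ii) with $J'$ and with a suitable $f_0$ supported on $E$. We obtain $\theta$ such that $|\sum_{n\in J'}e(Q_x(n)+\theta P_l(n))|\ge\delta^{O(1)}N$ for a proportion $\delta^{O(1)}$ of $x\in E$. By Lemma \ref{weyl} and the pigeonhole principle, for a proportion $\delta^{O(1)}$ of these $x$ the polynomial $Q_x$ agrees on $[N]$, modulo $1$, with one polynomial $Q_*$ of degree less than $d_l$, up to a constant and an error $\delta_1/20$. For them \eqref{Qx} holds with $Q_*$ and $\delta_1/2$.

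Let $f$ be the restriction of $f_l$ to the $O(1)$ relevant $l$-blocks. By Plancherel's theorem,
\[
\int_\T|\widehat f(\xi)|^2\,|\E_{n\in[N]}1_{J'}(n)e(Q_*(n)+\xi P_l(n))|^2\,d\xi\ge\delta^{O(1)}N^{d_l}.
\]
Since $\int|\widehat f|^2\ll N^{d_l}$, half of this comes from $\xi$ at which the second factor is at least $\delta^{O(1)}$. By Lemma \ref{weyl} such $\xi$ lie within $\delta^{-O(1)}N^{-d_l}$ of $\Theta_{\delta^{-O(1)}}$, in a set of measure $\delta^{-O(1)}N^{-d_l}$. So $|\widehat f(\xi)|\ge\delta^{O(1)}N^{d_l}$ for one of them.
\end{proof}

Theorem \ref{minor} follows by taking $l=k$ and $\delta=R^{-c_1}$ with $c_1$ small. We choose $c_1$ to work also for each subfamily $P_1,\ldots,P_l$, and we put $\gamma=c_1/4$.

\section{A covering theorem for the linear pair}

Fix $\tau>1$ and let $\D=\{\lfloor\tau^i\rfloor:i\ge0\}$. In this section $0<\kappa\le1/2$ is fixed, $S$ is a large integer, and $\cN\subset\D$ is a finite set of scales, all satisfying $\log N\ge S^\kappa$. Means and densities in $x$ are taken over $[M]$, for any $M$ sufficiently large in terms of $\cN$.

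For $t\in[S]$ let $W_{N,t}=\Z\cap((t-1)N/S,tN/S]$. Given an even integer $p$, a \textit{test weight} is a tuple $\phi=(\phi_t)_{t\in[S]}$ with $\phi_t\in\cT_S$ and $\norm{\phi_t}_p\le1$. For functions $u,v$ on $\Z$ and $x\in\Z$, define a linear functional $B_N(u,v;x)$ on $\cT_S^S$ by
\[
B_N(u,v;x)[\phi]=\frac1N\sum_{t\in[S]}\sum_{n\in W_{N,t}}u(x+an)v(x+bn)\phi_t(n).
\]
The norm $\norm\cdot_*$ of a functional is the supremum of its modulus over test weights.

\begin{thm}[Covering theorem]\label{cover}
For every $0<\eps<1$ there are an even $p$ and $c>0$, independent of $\kappa$, such that the following holds. There is a partition of $\Z$ into intervals of length $\asymp\min\cN$, depending only on $\cN,a,b$. For all $1$-bounded $f,g$ there are sets $\cS(x)\subset\cN$, constant on each of these intervals, such that outside a set of density $O(S^{-c})$ we have $|\cS(x)|\le S^\eps$ and
\[
\max_{N\in\cN}\ \min_{N'\in\cS(x)}\norm{B_N(f,g;x)-B_{N'}(f,g;x)}_*\ll S^{-c}.
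\]
\end{thm}

We first prove the combinatorial lemma. The set $\Theta_S$ is not a group, so we cannot simply pass to a quotient. We get around this by growing balls, a device from graph decomposition \cite{Awe}.

\begin{lem}\label{events}
Let $L\ge S$, and let $V$ be a set of size at most $L$, with weights $\pi(v)\in[1/L,1]$ and points $z_v\in\T$. Put $\rho(v,w)=\dist(z_v-z_w,\Theta_S)$ and $\rho_0=\exp(-C\log^2L)$, with $C$ a large absolute constant. There are sets $\cE(v)\subset\Z$ such that
\[
\sum_v\pi(v)|\cE(v)|\ll\pi(V)\log L,
\]
and $\lfloor\log_2(1/\rho(v,w))\rfloor\in\cE(v)\cup\cE(w)$ whenever $0<\rho(v,w)\le\rho_0$.
\end{lem}

\begin{proof}
Join $v$ and $w$ if $\rho(v,w)\le\rho_0$. Pick a vertex $v_0$, let $V_i$ be the ball of radius $i$ about it in this graph, and let $i$ be least with $\pi(V_{i+1})\le2\pi(V_i)$. Then $i\le2\log_2L$.

Following a path from $v_0$ to $v\in V_{i+1}$, write $z_v=z_{v_0}+\theta_v+y_v$, where $\theta_v$ has denominator at most $S^{i+1}$ and $y_v$ is real with $|y_v|\le(i+1)\rho_0$. Suppose that $v,w\in V_{i+1}$ are adjacent, and let $\beta\in\Theta_S$ be nearest to $z_v-z_w$. Then $\theta_v-\theta_w-\beta$ has denominator at most $S^{2i+3}$ and lies within $(2i+3)\rho_0$ of $0$, so it vanishes. Hence $\rho(v,w)=|y_v-y_w|$.

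Let $n(v,s)$ be the number of $w\in V_{i+1}$ with $|y_w-y_v|<2^{-s}$. Put $s$ into $\cE(v)$ if $n(v,s-1)\ge2n(v,s+2)$. As $n(v,\cdot)$ is monotone with values in $[1,L]$, this adds $O(\log L)$ integers for each $v\in V_{i+1}$. If $2^{-s-1}<|y_v-y_w|\le2^{-s}$, the open intervals of radius $2^{-s-2}$ about $y_v$ and $y_w$ are disjoint, and both lie within $2^{-s+1}$ of either point. So $s$ has been given to whichever of $v,w$ has the smaller value of $n(\cdot,s+2)$.

This deals with all edges meeting $V_i$, at a cost $O(\pi(V_i)\log L)$. Delete $V_i$ and repeat in the remaining graph.
\end{proof}

We use two grids, as in the one-third trick. For $\sigma\in\{0,1/3\}$, the \textit{cells} are the sets $\Z\cap4^i([m,m+1)+\sigma)$ with $i\ge0$ and $m\in\Z$. Cells of one grid are nested or disjoint. Let $\ell(N)$ be the least power of $4$ that is at least $16(|a|+|b|)N$, and let $I_N(x)$ be the cell of length $\ell(N)$ containing $x$. Call $N$ \textit{good} for $x$ if $x$ lies in neither the first nor the last of the $16$ subcells of $I_N(x)$ of length $\ell(N)/16$. Then $x+an$ and $x+bn$ lie in $I_N(x)$ for $n\in[N]$. Cell boundaries of length $\ell(N)$ in the two grids are at least $\ell(N)/3$ apart, so each $N$ is good for $x$ in at least one grid. For now we fix a grid.

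Let $\delta\le S^{-12}$. We approximate $f$ on each cell $I$ by penalised least squares, as in the lasso \cite{Tib}. For a complex measure $\mathfrak m$ on $\T$, write $u_{\mathfrak m}(y)=\int e(\xi y)\,d\mathfrak m(\xi)$ and
\[
C_I(\mathfrak m)=\norm{f-u_{\mathfrak m}}_{L^2(I)}^2+2\delta\norm{\mathfrak m},
\]
where $\norm{\mathfrak m}$ is the total variation. By weak-$*$ compactness, $C_I$ attains its minimum $E(I)\in[0,1]$ at some $\mathfrak m_I$. Put $f_I=u_{\mathfrak m_I}$, and define $g_I$ in the same way. Comparing $\mathfrak m_I$ with $0$ and with its perturbations by small point masses gives
\begin{equation}\label{lasso}
\norm{f_I}_\infty\le1/\delta,\qquad\norm{f_I}_{L^2(I)}\le2,\qquad\sup_\xi|\E_{y\in I}(f-f_I)(y)e(\xi y)|\le\delta.
\end{equation}
Convexity along the segment from $\mathfrak m_I$ to $\mathfrak m$ gives $C_I(\mathfrak m)\ge E(I)+\norm{u_{\mathfrak m}-f_I}_{L^2(I)}^2$. Also $|I|C_I(\mathfrak m)$ is nonnegative and additive in $I$. So for disjoint cells $I'\subset I$,
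\begin{equation}\label{energy}
\sum_{I'}|I'|\,\norm{f_I-f_{I'}}_{L^2(I')}^2\le|I|E(I)-\sum_{I'}|I'|E(I').
\end{equation}

Write $B_N(x)=B_N(f,g;x)$, and $B_N^\delta(x)=B_N(f_I,g_I;x)$ with $I=I_N(x)$. A test weight has at most $S^3$ Fourier coefficients, each of modulus at most $1$. Apply Lemma \ref{pair} to the restrictions to $I$ of the pairs $(f-f_I,g)$ and $(f_I,g-g_I)$. For each cell $I$ of length $\ell(N)$ we get
\begin{equation}\label{single}
\E_{x\in I}1_{N\text{ good for }x}\norm{B_N(x)-B_N^\delta(x)}_*\ll S^3\delta^{1/2}\le\delta^{1/4}.
\end{equation}

\begin{prop}\label{select}
Let $0<\eta\le1/100$, let $p$ be large in terms of $\eta$, and let $\cN_\delta$ consist of the $N\in\cN$ with $\log N\ge\delta^{-\kappa/12}$. There are sets $\cS_\delta(x)\subset\cN_\delta$ of scales good for $x$ such that:
\begin{enumerate}
\item[(i)] whether $N\in\cS_\delta(x)$ depends only on the cell of length $\ell(N)/16$ containing $x$;
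\item[(ii)] the mean of $|\cS_\delta(x)|$ is $O(\delta^{-5\eta})$;
\item[(iii)] outside a set of density $O(\delta)$, for each $N\in\cN_\delta$ good for $x$ there is $N'\in\cS_\delta(x)$ with $\norm{B_N^\delta(x)-B_{N'}^\delta(x)}_*\ll\delta^{\eta/3}$.
\end{enumerate}
\end{prop}

\begin{proof}
Put $\lambda=\delta^\eta$ and $K=\log(1/\delta)$. Suppose that $N$ is good for $x$, that $u,v$ are bounded by $\delta^{-O(1)}$, and that the product of their $L^2(I_N(x))$ norms is $O(\lambda)$. H\"older's inequality and \eqref{means} give
\begin{equation}\label{holder}
\norm{B_N(u,v;x)}_*\ll\delta^{-O(1/p)}\lambda^{1-1/p}\ll\delta^{\eta/3}.
\end{equation}

\textit{Step 1: stopping cells.} The cells of length $\ell(\max\cN)$ are stopping cells. If $I$ is a stopping cell, then so are the maximal cells $I'\subset I$ on which $f_I-f_{I'}$ or $g_I-g_{I'}$ has $L^2(I')$ norm greater than $\lambda$. Summing \eqref{energy} for $f$ and $g$ over stopping cells, we see that the mean number of stopping cells containing $x$ is $O(\lambda^{-2})$.

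Fix a stopping cell $I$, and expand $f_I$ on $I$ in the characters with frequencies in $|I|^{-1}\Z/\Z$. The coefficients of any single exponential have $\ell^{3/2}$ norm $O(1)$, so those of $f_I$ have $\ell^{3/2}$ norm $O(1/\delta)$. Let $f^\flat$ be the sum of the terms with coefficient at least $\delta^8$ in modulus, and define $g^\flat$ likewise. Then $f^\flat$ has $O(\delta^{-16})$ terms and coefficient sum $O(\delta^{-8})$, and $\norm{f_I-f^\flat}_{L^2(I)}\ll\delta$.

Call $x$ exceptional if it lies in a subcell of $I$ on which $f_I-f^\flat$ or $g_I-g^\flat$ has $L^2$ norm greater than $\lambda$. Considering maximal such subcells and summing over $I$, we find that exceptional points have density $O(\delta^2\lambda^{-4})=O(\delta)$.

\textit{Step 2: events.} Let $V$ be the set of terms of $f^\flat$ and $g^\flat$. To a term $ce(\xi\,\cdot)$ attach the weight $|c|^2/4$, and the point $a\xi$ or $-b\xi$ according as it belongs to $f^\flat$ or $g^\flat$. Then $\pi(V)\le2$. Apply Lemma \ref{events} with $L=\delta^{-17}$, and call the elements of $\cE(v)$ the events of $v$.

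For $N<N'$ in $\cN_\delta$, call an integer $s$ \textit{active} if $\delta^{20}N/2\le2^s\le\delta^{-20}N'$. Let $f^{N,N'}$ and $g^{N,N'}$ be the sums of the terms having an active event, and put $f'=f^\flat-f^{N,N'}$ and $g'=g^\flat-g^{N,N'}$. We claim that for every $x$,
\begin{equation}\label{stable}
\norm{B_N(f',g';x)-B_{N'}(f',g';x)}_*\ll\delta.
\end{equation}
Let $\xi,\xi'$ be frequencies of $f',g'$, let $\beta\in\Theta_S$, and put $\zeta=a\xi+b\xi'+\beta$. Note that $\delta^{-20}/N\le\rho_0$, by the definition of $\cN_\delta$. If $\delta^{20}/N'\le\norm\zeta\le\delta^{-20}/N$, then $\norm\zeta$ is the value of $\rho$ on these two terms, so one of them has an active event, which is impossible. Hence $N^{-1}\sum_{n\in W_{N,t}}e(\zeta n)$ and its analogue for $N'$ are either both $1/S+O(\delta^{20})$ or both $O(\delta^{20})$. Summing over $\xi,\xi',\beta,t$ proves \eqref{stable}.

\textit{Step 3: selection.} For $x\in I$, list in decreasing order the $N\in\cN_\delta$ that are good for $x$ and for which $I$ is the smallest stopping cell containing $I_N(x)$. Select the first. Having selected $N'$, select next the first later $N$ such that $f^{N,N'}$ or $g^{N,N'}$ has $L^2$ norm greater than $\lambda$ on $I_N(x)$ or on $I_{N'}(x)$. Let $\cS_\delta(x)$ consist of the scales selected for all stopping cells containing $x$. Property (i) holds by construction.

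Let $x$ be nonexceptional, let $N$ be listed but not selected, and let $N'$ be the last scale selected before it. On each of the cells $I'=I_N(x)$ and $I'=I_{N'}(x)$, the functions $f_{I'}-f'$ and $g_{I'}-g'$ have $L^2$ norm at most $3\lambda$. So (iii) follows from \eqref{holder} and \eqref{stable}.

\textit{Step 4: counting.} We use a two-parameter Rademacher--Menshov decomposition. Relabel all events, in increasing order, as $1,\ldots,Y$, where $Y\le\delta^{-O(1)}$. To a term with events $t_1<t_2<\cdots$ attach the points $(t_{i-1},t_i)$, where $t_0=0$. The term has an event in $[s,s']$ if and only if one of its points lies in $[0,s)\times[s,s']$, and then exactly one does.

For a product $Z$ of two dyadic integer intervals in $[0,Y]$, let $f_Z$ and $g_Z$ be the sums of the terms having a point in $Z$. Then each $f^{N,N'}$ is a sum of $O(K^2)$ functions $f_Z$, in which the second side of $Z$ consists of active events. The same holds for $g$. Each point lies in $O(K^2)$ rectangles, so Parseval's identity and Lemma \ref{events} give
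\[
\sum_Z\big(\norm{f_Z}_{L^2(I)}^2+\norm{g_Z}_{L^2(I)}^2\big)\ll K^3.
\]
Call $Z$ heavy for $x$ if $f_Z$ or $g_Z$ has $L^2$ norm at least $c\lambda/K^2$ on some subcell of $I$ containing $x$, where $c$ is small. The mean over $x\in I$ of the number of heavy rectangles is $O(\lambda^{-2}K^7)$.

Each pair of consecutive selected scales produces a heavy rectangle. By lacunarity an event is active for $O(K)$ such pairs, so each rectangle is produced $O(K)$ times. Thus on average $O(\lambda^{-2}K^8)$ scales are selected in $I$. Summing over stopping cells bounds the mean in (ii) by $O(\lambda^{-4}K^8)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{cover}]
Take $\eta=\eps/120$ and $\delta_0=S^{-12}$, and let $\delta$ run over the values $2^{-m}\delta_0$, $m\ge0$. Note that $\cN_\delta\subset\cN_{2\delta}$ and $\cN_{\delta_0}=\cN$. Let $\delta(N)\ll(\log N)^{-12/\kappa}$ be the least $\delta$ with $N\in\cN_\delta$. In each grid we discard the exceptional sets of Proposition \ref{select}(iii) and two further kinds of points.

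First, we discard $x$ if $\norm{B_N(x)-B_N^{\delta(N)}(x)}_*>\delta(N)^{1/8}$ for some good $N$. By \eqref{single}, these points have density $\ll\sum_N\delta(N)^{1/8}\ll1/S$.

Second, we discard $x$ if $\norm{B_N(x)-B_N^{\delta'}(x)}_*>\delta^{1/8}$ for some $\delta$, some $N\in\cS_\delta(x)$ and some $\delta'\in\{\delta,2\delta\}$ with $\delta'\le\delta_0$. By \eqref{single}, this inequality holds on a proportion $O(\delta^{1/8})$ of each cell of length $\ell(N)/16$ on which $N$ is good. By (i) and (ii), the discarded points have density $\ll\sum_\delta\delta^{1/8-5\eta}\ll S^{-1/2}$.

Let $x$ be a remaining point and let $N$ be good for it. Replace $B_N(x)$ by $B_N^\delta(x)$ with $\delta=\delta(N)$, and use (iii) to move to a scale in $\cS_\delta(x)$. At that scale, change $\delta$ to $2\delta$, and use (iii) again. Continue until a scale $N'\in\cS_{\delta_0}(x)$ is reached, and there return to $B_{N'}(x)$. The total error is $\ll\sum_\delta\delta^{\eta/3}\ll S^{-4\eta}$.

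Let $\cS(x)$ be the union of the sets $\cS_{\delta_0}(x)$ for the two grids. Its mean size is $O(S^{\eps/2})$, so its size is at most $S^\eps$ outside a set of density $O(S^{-\eps/2})$. It is constant on the common refinement of the two partitions into cells of length $\ell(\min\cN)/16$.
\end{proof}

\section{Periodic weights on short intervals}\label{sec:local}

The weights that we meet have periods that can be exponentially large in $R$. The next lemma transfers an estimate over the full period to every interval of polynomial length.

\begin{lem}\label{localise}
Let $\phi(x,n)$ be a trigonometric polynomial with frequencies in $\Theta_D\times\Theta_D$, where $D\ge2$, and with $\norm\phi_2\le1$. Suppose that for all periodic $u_0,u_1,u_2$,
\begin{equation}\label{periodic}
|\E_{x,n}u_0(x)u_1(x+an)u_2(x+bn)\phi(x,n)|\le\delta\norm{u_0}_2\norm{u_1}_2\norm{u_2}_2.
\end{equation}
Then for all $1$-bounded $u_1,u_2$ and all intervals $I,W$ of length at least $D^C$, with $C$ a large constant,
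\[
\E_{x\in I}|\E_{n\in W}u_1(x+an)u_2(x+bn)\phi(x,n)|\ll\delta^{1/4}+1/D.
\]
\end{lem}

\begin{proof}
The hypothesis is invariant under translations of $\phi$, and $|\phi|\le D^2$. Cutting $I\times W$ into squares, we may assume that $I=W=[M]$ with $M$ a large power of $D$. Remove the absolute value with a $1$-bounded function $u_0$ supported on $[M]$, and restrict $u_1,u_2$ to an interval of length $O(M)$. Apply \eqref{smooth} with $\eta=\delta^{1/2}$. By Cauchy--Schwarz the error is $O(\eta^{1/2})$. So it suffices to show that
\[
\sum_{x,n\in\Z}u_0(x)u_1(x+an)u_2(x+bn)\phi(x,n)\ll\delta^{1/2}M^2.
\]
Write this sum as $\sum_yu_2(y)G(y)$, where $G$ does not depend on $u_2$. It is enough to prove that $\int_\T|\widehat G|^2\ll\delta M^3$. If $\phi(x,n)=\sum_\beta\phi_\beta(x)e(\beta n)$, then
\begin{equation}\label{Ghat}
|a|\,\widehat G(\xi)=\sum_{\beta\in\Theta_D}\ \sum_{\zeta\in\T:\ a\zeta=b\xi-\beta}\widehat{u_1}(\zeta)\,\widehat{u_0\phi_\beta}(\xi-\zeta).
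\end{equation}
Let $Z(\xi)$ be the set of $\zeta$ occurring here, and call $\xi$ heavy if $\sum_{\zeta\in Z(\xi)}|\widehat{u_1}(\zeta)|^2>\delta M^2$. Since $a\ne b$, the difference $\xi-\zeta$ is uniformly distributed for each $\beta$. By Cauchy--Schwarz, Parseval and \eqref{HY}, the $\xi$ that are not heavy contribute
\[
\ll\delta M^2\sum_\beta\sum_{x\in[M]}|\phi_\beta(x)|^2\ll\delta M^3.
\]

Let $\Theta'=\{\theta:b\theta\in\Theta_D-\Theta_D\}$. Take a maximal set of heavy points $\xi_i$ with no difference within $1/M$ of $\Theta'$. The sets $Z(\xi_i)$ are disjoint and their union has spacing $\gg1/M$. By the large sieve there are $O(1/\delta)$ points $\xi_i$. The sets $\xi_i+\Theta'+[-1/M,1/M]$ cover all heavy points, so it remains to show that
\begin{equation}\label{coset}
\sum_{\theta\in\Theta'}|\widehat G(\xi+\theta)|^2\ll\delta^2M^4\qquad\text{for every }\xi.
\end{equation}
Choose $\zeta_0$ with $a\zeta_0=b\xi$. With $D'=O(D^{10})$ sufficiently large, put
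\[
v_0(y)=\sum_{\theta\in\Theta_{D'}}\widehat{u_0}(\xi-\zeta_0+\theta)e(\theta y),\qquad v_1(y)=\sum_{\theta\in\Theta_{D'}}\widehat{u_1}(\zeta_0+\theta)e(\theta y).
\]
By the large sieve $\norm{v_0}_2,\norm{v_1}_2\ll M$. Expanding and comparing with \eqref{Ghat} gives
\[
|a|\,\widehat G(\xi+\theta)=\E_{x,n}v_0(x)v_1(x+an)e(-\theta(x+bn))\phi(x,n)\qquad(\theta\in\Theta').
\]
So \eqref{coset} follows from \eqref{periodic} by duality.
\end{proof}

\begin{prop}\label{local}
There is $c_0>0$ with the following property. Let $H_3,\ldots,H_k\in\cT_{2R}$ be tame. Suppose that either
\begin{enumerate}
\item[(a)] $H_0=\nu_{R^\gamma}$ and some $H_j$ with $j\ge3$ has no frequency in $\Theta_R$, or
\item[(b)] $H_0=\nu_{(2R)^\gamma}-\nu_{R^\gamma}$.
\end{enumerate}
Put $\phi(x,n)=H_0(n)\prod_{j\ge3}H_j(x+P_j(n))$. Then for all $1$-bounded $u_1,u_2$ and all intervals $I,W$ of length at least $R^C$, with $C$ a large constant,
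\[
\E_{x\in I}|\E_{n\in W}u_1(x+an)u_2(x+bn)\phi(x,n)|\ll R^{-c_0}.
\]
\end{prop}

\begin{proof}
Let $\Gamma$ be the mean on the left of \eqref{periodic}. It is the limit as $N\to\infty$ of the corresponding means over $[N^{d_k}]\times[N]$.

Suppose first that the $u_i$ are $1$-bounded, and truncate $H_3,\ldots,H_k$. In case (a), expand $H_0$ into at most $R^{2\gamma}$ characters and absorb them into $u_0,u_1$. The distinguished truncated function is periodic, with Fourier coefficients $O(R^{-2})$ on $\Theta_R$. So it is $(R,N^{d_j})$-minor for large $N$, and Theorem \ref{minor} gives $\Gamma\ll R^{2\gamma+k\eps-c_1}$. In case (b), truncate $H_0$ too, and use Lemma \ref{weight} and Theorem \ref{control}(ii). In both cases $\Gamma\ll R^{-c}$ for some $c>0$.

Now suppose only that $\norm{u_i}_2\le1$. Any two of $x,x+an,x+bn$ parametrise a subgroup of $\Z^2$ of bounded index. H\"older's inequality applied to the three pairwise products gives $\E_{x,n}|v_0(x)v_1(x+an)v_2(x+bn)|\ll\prod\norm{v_i}_{3/2}$. Taking $v_i=|u_i|^{7/6}$, we deduce $\Gamma\ll\norm\phi_7\prod\norm{u_i}_{7/4}$. The part of $u_i$ where $|u_i|>Y$ has $L^{7/4}$ norm at most $Y^{-1/7}$. Therefore $\Gamma\ll Y^3R^{-c}+R^\eps Y^{-1/7}$. Choose $Y=R^{c/4}$, and apply Lemma \ref{localise} to $R^{-\eps}\phi$ with $D=(2R)^k$.
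\end{proof}

\section{Maximal estimates via the theorem of Ionescu and Wainger}

Fix an even Schwartz function $\psi$ on $\R$ with $1_{[-1/2,1/2]}\le\widehat\psi\le1_{[-1,1]}$. For a bounded $f\colon\Z\to\C$ and $L>2R^2$, put
\[
c_{\theta,L}(y)=\frac1L\sum_m\psi\Big(\frac{m-y}L\Big)f(m)e(-\theta m),\qquad\Pi_{R,L}f(y)=\sum_{\theta\in\Theta_R}c_{\theta,L}(y)e(\theta y).
\]
If $f$ is $1$-bounded, then
\begin{equation}\label{lip}
c_{\theta,L}(y)\ll1,\qquad c_{\theta,L}(y)-c_{\theta,L}(y')\ll|y-y'|/L.
\end{equation}
The operator $\Pi_{R,L}$ is a convolution. Its kernel is $\ll R^2L^{-1}(1+|m|/L)^{-10}$ and its multiplier is $\widehat\psi(L\dist(\xi,\Theta_R))$. It acts on functions on $X$ through the sequences $y\mapsto f(T^y\omega)$, with the same multiplier in the spectral representation of $T$. We need the version of the Ionescu--Wainger theorem \cite{IW} for canonical fractions.

\begin{thm}[\cite{KMPWW}]\label{IW}
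Let $p$ be even and $\eps,\kappa>0$. If $L\ge\exp(R^\kappa)$, then $\Pi_{R,L}$ has norm $\ll_{p,\eps,\kappa}R^\eps$ on $\ell^p(\Z)$.
\end{thm}

\begin{lem}\label{proj}
Let $f$ be $1$-bounded and $L\ge\exp(R^\kappa)$.
\begin{enumerate}
\item[(i)] $\Pi_{R,L}f$ is tame on intervals of length at least $L$, and the polynomials $\sum_{\theta\in\Theta_R}c_{\theta,L}(y)e(\theta\,\cdot)$ are tame, uniformly in $y$ and $f$.
\item[(ii)] For every interval $B$ and every $\xi$,
\[
\sum_{y\in B}\Pi_{R,L}f(y)e(\xi y)=\widehat\psi(L\dist(\xi,\Theta_R))\sum_{y\in B}f(y)e(\xi y)+O(R^2L).
\]
\end{enumerate}
\end{lem}

\begin{proof}
On an interval of length $\asymp L$, the values of $f$ at distance more than $RL$ contribute $O(1)$. So Theorem \ref{IW} bounds the $L^p$ norm of $\Pi_{R,L}f$ there by $O(R^{1/p+\eps})$. By \eqref{lip}, the polynomial in (i) equals $\Pi_{R,L}f+O(1)$ within distance $L/R^2$ of $y$. By \eqref{means}, its $L^p$ norm is $O(R^{3/p+\eps})$. Since $p$ is arbitrary and the norms increase with $p$, this proves (i). For (ii), note that translating $B$ by $m$ changes the sum on the right by $O(|m|)$, and use the bound on the kernel.
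\end{proof}

From now on $f_1,\ldots,f_k$ are $1$-bounded functions on $X$. Fix integers $m_3>\cdots>m_k>m_{k+1}=1$ with each ratio $m_j/m_{j+1}$ sufficiently large. Put $L_j(R)=N^{d_j}/R^{m_j}$ and $\D_R=\{N\in\D:\log N\ge R^\kappa\}$, where $\kappa>0$ will be chosen in Section \ref{sec:final}. For $N\in\D_R$, let $A_N^R$ be obtained from $A_N$ by replacing $\nu$ with $\nu_{R^\gamma}$ and $f_j$ with $\Pi_{R,L_j(R)}f_j$ for all $j\ge3$.

We pass from $A_N^R$ to $A_N^{2R}$ by changing one factor at a time. First we change each $L_j(R)$ to $L_j(2R)$; we call the resulting differences \textit{width terms}. Then we change $\Theta_R$ to $\Theta_{2R}$ in each projection, and finally we change the weight; these differences are the \textit{denominator terms}. All the factors are $O(R^2)$.

\begin{prop}\label{width}
If $X_N$ is a width term, then $\mu(\sup_{N\in\D_R}|X_N|>1/R)\ll1/R$.
\end{prop}

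\begin{proof}
One factor of $X_N$ is $g_N=\Pi_{R,L_j(2R)}f_j-\Pi_{R,L_j(R)}f_j$. Its multiplier is supported where $\dist(\xi,\Theta_R)\asymp R^{m_j}N^{-d_j}$, so $\sum_N\norm{g_N}_{L^2(X)}^2\ll1$. We work along an orbit, with $x\in I=[N^{d_j}]$. In this proof the exponents $O(1)$ do not depend on the $m_i$.

Put $R_*=R^{m_j/2}$. Within $R_*N^{-d_j}$ of $\Theta_{R_*}$, the multipliers of the two projections are both $1$ or both $0$. By Lemma \ref{proj}(ii), $g_N$ is $(R_*,N^{d_j})$-minor.

Cut $[N]$ into $Y=\lceil R_*^{c_1/2}\rceil$ intervals of nearly equal length. On each, replace the coefficients $c_{\theta,L}(x+P_i(n))$ with $i>j$ by constants. By \eqref{lip} the error is $O(R^{O(1)+m_{j+1}}/Y)$. Now expand these factors and the weight into characters, and split $n$ into residue classes. We obtain $R^{O(1)}Y$ averages to which Theorem \ref{minor} for $P_1,\ldots,P_j$ applies. Hence
\[
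\E_{x\in I}|X_N|\ll R^{O(1)}\big(R^{m_{j+1}}/Y+YR_*^{-c_1}\big)\ll R^{-c_1m_j/8}.
\]

On the other hand, $X_N(x)\ll R^{O(1)}\E_{n\in[N]}|g_N(x+P_j(n))|$. Let $\Sigma$ be the mean of $|g_N|^2$ over $[-CN^{d_j},CN^{d_j}]$, with $C$ large. The Hausdorff--Young and H\"older inequalities and \eqref{moments} give $\norm{X_N}_{L^r(I)}\ll R^{O(1)}\Sigma^{1/2}$. So the proportion of $x\in I$ with $|X_N|>1/R$ is
\[
\ll\min\big(R^{1-c_1m_j/8},\,R^{O(1)}\Sigma^{r/2}\big)\ll\Sigma/R,
\]
where we took the geometric mean with weights $1-2/r$ and $2/r$. Integrating over $X$ gives $\mu(|X_N|>1/R)\ll\norm{g_N}_{L^2(X)}^2/R$. Now sum over $N$.
\end{proof}

For the denominator terms we use the $t$-variation of a sequence $(v_N)$ in a normed space. This is the supremum of $(\sum_i\norm{v_{N_{i+1}}-v_{N_i}}^t)^{1/t}$ over increasing sequences $(N_i)$. If it is at most $V$, then every $\lambda$-separated subset of $\{v_N\}$ has at most $1+(V/\lambda)^t$ elements. We use Bourgain's variational inequality \cite[Section 3]{Bou89}, transferred to $X$: for $t>2$ and any $\theta$, the $t$-variation in $L\ge2$ of $L^{-1}\sum_m\psi(m/L)e(-\theta m)f(T^m\omega)$ has $L^2(X)$ norm $O_t(\norm f_{L^2(X)})$.

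\begin{prop}\label{denominator}
If $X_N$ is a denominator term, then $\mu(\sup_{N\in\D_R}|X_N|>R^{-c})\ll R^{-c}$ for some $c>0$.
\end{prop}

\begin{proof}
By monotone convergence we may restrict $N$ to a finite set $\cN\subset\D_R$. Fix $0<\sigma<1$ with $r(1-2\sigma)\ge2+2\sigma$. Let $S=\lceil R^C\rceil$ with $C$ large, and let $\eta>0$ be small in terms of $\sigma$ and $c_0$. For $\omega\in X$, apply Theorem \ref{cover}, with a smaller $\kappa$, to the values of $f_1,f_2$ along the orbit of $\omega$. We obtain $p$, $c_2>0$, a partition of $\Z$ into intervals that we call \textit{pieces}, and sets $\cS(x)$. Outside a set of density $O(R^{-c_2})$, we have $|\cS(x)|\le R^\eta$ and the approximation holds with error $O(R^{-c_2})$. Lastly, let $\eps$ be small in terms of $\eta$ and $c_2$.

\textit{Step 1: freezing the coefficients.} For $j\ge3$, the $j$th factor of $X_N$ is $\sum_\theta c_{\theta,L}(y)e(\theta y)$ with $L=L_j(2R)$, where $\theta$ runs over $\Theta_R$, $\Theta_{2R}$ or $\Theta_{2R}\setminus\Theta_R$. Let $H_0$ be the weight in $X_N$. For a piece with left endpoint $x_0$, and $t\in[S]$, put
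\[
H_{j,N,t}=\sum_\theta c_{\theta,L}\big(x_0+P_j(\lfloor tN/S\rfloor)\big)e(\theta\,\cdot).
\]
These polynomials are tame by Lemma \ref{proj}. By \eqref{lip}, for $x$ in the piece,
\begin{equation}\label{frozen}
X_N(T^x\omega)=B_N(f_1,f_2;x)[\phi]+O(1/R),\qquad\phi_t(n)=H_0(n)\prod_{j\ge3}H_{j,N,t}(x+P_j(n)).
\end{equation}
Here $\phi_t\in\cT_S$ depends on $x$ and $N$.

\textit{Step 2: variation.} The $(2+\sigma)$-variation of $N\mapsto H_{j,N,t}$ in the norm $\norm\cdot_2$ has the form $V_{j,t}(T^{x_0}\omega)$. We claim that $\norm{V_{j,t}}_{L^2(X)}\ll\log R$.

As a function of $\omega$, the coefficient $c_{\theta,L}(m)$ is obtained from $f_j$ by the spectral multiplier $e((\xi-\theta)m)\widehat\psi(L\norm{\xi-\theta})$. For different $\theta$ these multipliers are supported on disjoint arcs, which may be chosen independently of $N$. Changing $m$ from $P_j(\lfloor tN/S\rfloor)$ to $0$ changes the multiplier by
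\[
\ll\min(1,N^{d_j}\norm{\xi-\theta})\,1_{N^{d_j}\norm{\xi-\theta}\le(2R)^{m_j}}.
\]
The squares of these quantities sum over $N$ and $\theta$ to $O(\log R)$, so we may take $m=0$. Then we apply the variational inequality to the spectral projection of $f_j$ on each arc. The claim follows from Minkowski's inequality and the orthogonality of these projections.

Discard a piece if $V_{j,t}(T^{x_0}\omega)>S$ for some $j,t$, or if $\max_jV_{j,t}(T^{x_0}\omega)>R^\eta$ for more than $R^{-\eta}S$ values of $t$. By Chebyshev's inequality, the density $d(\omega)$ of the discarded pieces satisfies $\int d\,d\mu\ll R^{-\eta/2}$. We work on a remaining piece $I$ with $|\cS(x)|\le R^\eta$.

\textit{Step 3: the size of the weights.} For each $j,t$, the family $\{H_{j,N,t}\}_N$ has a $1/R$-net of size $R^{O(1)}$ in $\norm\cdot_2$. This is an $O(1)$-net in the uniform norm. For each member $H$ and each even $p_1$, \eqref{means} gives $\E_{x\in I}\E_n|H(x+P_j(n))|^{p_1}\ll1+\norm H_{p_1}^{p_1}$. Take $p_1$ large, and use tameness, Markov's inequality and a union bound. Outside a proportion $O(1/R)$ of $x\in I$,
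\begin{equation}\label{size}
\norm{H_{j,N,t}(x+P_j(\cdot))}_{kp}\ll R^\eps\qquad\text{for all }j,N,t.
\end{equation}

\textit{Step 4: chaining.} Fix $t$ with $\max_jV_{j,t}(T^{x_0}\omega)\le R^\eta$, fix $j$, and write $\norm H_x^2=\E_n|H(x+P_j(n))|^2$. As a function of $x$, this has the Fourier coefficients of $|H|^2$ multiplied by $G_j$. For tame $H\in\cT_{2R}$, the estimates \eqref{HY} and \eqref{moments} and interpolation give
\begin{equation}\label{improve}
\big(\E_{x\in I}\norm H_x^{2r}\big)^{1/r}\ll\norm H_4^2\ll R^\eps\norm H_2^{1-\sigma}.
\end{equation}
Choose $i_0$ with $2^{\sigma i_0}\asymp R^{5\eta}$. For $i\ge i_0$, let $\mathcal F_i$ be a maximal $2^{-i}$-separated subset of $\{H_{j,N,t}\}_N$. It has $O(R^{3\eta}2^{(2+\sigma)i})$ elements. Link each element of $\mathcal F_{i+1}$ to an element of $\mathcal F_i$ within $2^{-i}$. By \eqref{improve}, the difference $H$ along one link has $\norm H_x^2>2^{-\sigma i}$ for a proportion $O(R^\eta2^{-(2+2\sigma)i})$ of $x\in I$. Sum over all links. Outside a proportion $O(R^{-\eta})$ of $x\in I$, every $H_{j,N,t}$ is then within $O(R^{-2\eta})$ of $\mathcal F_{i_0}$ in the seminorm $\norm\cdot_x$. If this holds for all $j$, call $t$ \textit{regular} for $x$.

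Let $\Phi_t$ be the set of functions $H_0(n)\prod_jH_j(x+P_j(n))$ with each $H_j$ in the corresponding net $\mathcal F_{i_0}$. Then $|\Phi_t|\le R^{O(\eta)}$, and Proposition \ref{local} applies to each member. For the values of $t$ not considered in this step, put $\Phi_t=\emptyset$ and call $t$ irregular. Outside a proportion $O(R^{-\eta/2})$ of $x\in I$, only $O(R^{-\eta/2}S)$ values of $t$ are irregular.

\textit{Step 5: conclusion.} Let $x$ lie outside all the exceptional sets, and let $N\in\cN$. In \eqref{frozen}, replace $\phi_t$ by the approximating member of $\Phi_t$ if $t$ is regular, and by $0$ otherwise. Call the result $\phi'$. By \eqref{size}, \eqref{means} and Cauchy--Schwarz, the error is $O(R^{k\eps-\eta/2})$. Also $\phi'$ is $O(R^{k\eps})$ times a test weight, so we may change $N$ to some $N'\in\cS(x)$. Thus
\[
\sup_{N\in\cN}|X_N(T^x\omega)|\ll R^{k\eps}(R^{-\eta/2}+R^{-c_2})+Z(x),
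\]
where
\[
Z(x)=\sum_{N'\in\cS(x)}\E_{t\in[S]}\sum_{\varphi\in\Phi_t}\big|\E_{n\in W_{N',t}}f_1(T^{x+an}\omega)f_2(T^{x+bn}\omega)\varphi(x,n)\big|.
\]
The sets $\cS(x)$ and $\Phi_t$ are constant on $I$. So Proposition \ref{local} gives $\E_{x\in I}Z(x)\ll R^{O(\eta)-c_0}\ll R^{-c_0/2}$.

It follows that for some $c>0$, the set of $x$ with $\sup_N|X_N(T^x\omega)|>R^{-c}$ has density $O(R^{-c})+d(\omega)$. Both this density and $d(\omega)$ are measurable in $\omega$. Integrating over $X$ finishes the proof.
\end{proof}

\section{Proof of the main theorem from the maximal estimates}\label{sec:final}

\begin{proof}[Proof of Theorem \ref{main}]
We may assume that the $f_j$ are $1$-bounded. If $N\le N'\le\tau N+\tau$, then $|A_N-A_{N'}|\le2(\tau-1)+o(1)$, by the prime number theorem when $\nu=\Lambda$. So it suffices to prove convergence along $\D$ for each $\tau>1$. Let $R$ run over large powers of $2$.

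\textit{Step 1: the minor arcs.} For large $N\in\D$, let $R=R(N)$ be largest with $N\in\D_R$, so that $\log N\asymp R^\kappa$. We claim that if $\kappa$ is small, then
\begin{equation}\label{remainder}
\norm{A_N-A_N^R}_{L^1(X)}\ll R^{-c_3},
\end{equation}
where $c_3>0$ does not depend on $\kappa$. It is enough to bound the mean over $x\in[N^{d_k}]$ along each orbit.

We first replace $\nu$ by $\nu_{R^\gamma}$. After truncating $\nu_{R^\gamma}$, the difference of the weights is $O(R^\eps+R^\kappa)$. By Lemma \ref{weight} and Theorem \ref{control}(ii), the error is $O((R^\eps+R^\kappa)R^{-c\gamma})$, with $c>0$ independent of $\kappa$ and $\eps$.

Next we expand $\nu_{R^\gamma}$ into characters, and replace $f_j$ by $\Pi_{R,L_j(R)}f_j$ for $j=3,\ldots,k$ in turn. By Lemma \ref{proj}(i) we may truncate the projections. By Lemma \ref{proj}(ii), the difference between $f_j$ and its truncated projection is $(R,N^{d_j})$-minor. Theorem \ref{minor} bounds the error by $O(R^{2\gamma+k\eps-c_1})$. This proves \eqref{remainder}.

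Fix a small $\kappa<c_3$. Then \eqref{remainder} is summable over $N\in\D$, so $A_N-A_N^{R(N)}\to0$ almost everywhere.

\textit{Step 2: the major arcs.} By Propositions \ref{width} and \ref{denominator} and the Borel--Cantelli lemma, the series $\sum_R\sup_{N\in\D_R}|A_N^{2R}-A_N^R|$ converges almost everywhere. Together with Step 1, this gives
\begin{equation}\label{approx}
\lim_{R\to\infty}\ \limsup_{N\in\D}|A_N-A_N^R|=0\qquad\text{almost everywhere.}
\end{equation}

\textit{Step 3: fixed $R$.} For rational $\theta$, let $f_{j,\theta}$ be the projection of $f_j$ to the eigenspace of $T$ with eigenvalue $e(\theta)$. By Birkhoff's theorem, the forward and backward averages of $f_j(T^m\omega)e(-\theta m)$ converge to $f_{j,\theta}(\omega)$ almost everywhere. The ratio $N^{d_j}/L_j(R)$ is now fixed. So summation by parts shows that $c_{\theta,L_j(R)}(y)\to f_{j,\theta}(\omega)$, uniformly for $y\ll N^{d_j}$. Therefore
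\[
A_N^R(\omega)=\E_{n\in[N]}f_1(T^{an}\omega)f_2(T^{bn}\omega)\,\phi_\omega(n)+o(1),\qquad\phi_\omega(n)=\nu_{R^\gamma}(n)\prod_{j\ge3}\sum_{\theta\in\Theta_R}f_{j,\theta}(\omega)e(\theta P_j(n)).
\]
The weight $\phi_\omega$ has period $R!$. Bourgain's double recurrence theorem \cite{Bou90} states that $\E_{n\in[N]}f(T^{a'n}\omega)g(T^{b'n}\omega)$ converges almost everywhere for all integers $a',b'$ and bounded $f,g$. Applying it on each residue class modulo $R!$, we see that $A_N^R$ converges almost everywhere. By \eqref{approx}, so does $A_N$.

The limit of $A_N^R$ depends on $f_3,\ldots,f_k$ only through the functions $f_{j,\theta}$ with $\theta$ rational. By \eqref{approx} the same holds for the limit of $A_N$, which gives the last assertion of the theorem.
\end{proof}

\end{document}
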